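\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,text={6.1in,8.6in},centering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\Leb}{Leb}

\begin{document}
\title[Diffeomorphisms close to a neutral center]{Dynamics of partially hyperbolic diffeomorphisms close to a neutral center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider transitive partially hyperbolic diffeomorphisms with a one-dimensional neutral center, in any dimension. If the strong bundles are not jointly integrable, then every $C^2$-small perturbation is topologically mixing and has a minimal strong foliation. This is a Denjoy/Duminy type result, and it is false in the $C^1$-topology. As a consequence, we determine exactly which transitive Anosov flows have a $C^2$-robustly transitive time-one map.
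\end{abstract}

\maketitle

\section{Introduction}

By Denjoy's theorem, a $C^2$-diffeomorphism of the circle has no minimal invariant Cantor set. Duminy found a version of this fact for groups generated by maps close to rotations, see~\cite{Na}. Barrientos and Raibekas~\cite{BR} carried it over to semigroups. They showed that, for a pair of maps close to rotations, an invariant interval is essentially the only obstruction to minimality. Their argument has two parts. A cycle brings every point to a fixed small domain, and on this domain bounded distortion produces an expanding return map. Thus every interval grows until it meets the orbit that one wants to prove dense. Control of the distortion is essential, as the $C^1$ examples of Shinohara~\cite{Sn} show.

In this paper we apply that strategy to a single diffeomorphism of a closed connected manifold $M$. The circle is replaced by the center leaves, and the choice of a generator by the choice of a point in an unstable leaf. The role of the rotations is played by diffeomorphisms with neutral center, such as time-one maps of Anosov flows and isometric circle extensions of Anosov maps. Many of these are stably ergodic, and Bonatti and D\'iaz~\cite{BD} found robustly transitive diffeomorphisms arbitrarily close to the time-one map of any transitive Anosov flow. The problem is to decide whether the unperturbed maps are themselves robustly transitive. They have no hyperbolic periodic points, so the usual mechanisms are not available.

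We need some definitions to state the results.

A diffeomorphism $g$ is \emph{partially hyperbolic} if it has a dominated invariant splitting $TM=E^s\oplus E^c\oplus E^u$, where $E^s$ and $E^u$ are nontrivial, $E^s$ is uniformly contracted and $E^u$ is uniformly expanded. These two bundles are tangent to the \emph{strong foliations} $W^s$ and $W^u$. We say that $g$ has \emph{neutral center} if $\dim E^c=1$ and, for some $C_0\geq1$,
$$
C_0^{-1}\leq \|Dg^n|_{E^c(x)}\|\leq C_0\quad\text{for all $x\in M$ and $n\in\mathbb{Z}$.}
$$
The strong bundles are \emph{jointly integrable} if all small quadrilaterals made of stable and unstable legs close up (see Definition~\ref{d:cycle}). A foliation is \emph{minimal} if all its leaves are dense. A property of $g$ is \emph{$C^r$-robust} if it holds on a neighborhood of $g$ in $\mathrm{Diff}^r(M)$. The perturbations need not preserve a volume.

\begin{mainthm}[Duminy for a neutral center]
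\label{thmA}
Let $g$ be a transitive partially hyperbolic $C^2$-diffeomorphism with neutral center, whose strong bundles are not jointly integrable. For every $B>0$ there is a $C^1$-neighborhood $\cU$ of $g$ such that, for every $C^2$-diffeomorphism $f\in\cU$ with $\|f\|_{C^2}\leq B$,
\begin{itemize}
\item at least one of the strong foliations of $f$ is minimal, and
\item $f$ is topologically mixing.
\end{itemize}
In particular, $g$ is $C^2$-robustly topologically mixing.
\end{mainthm}

A single quadrilateral that does not close is enough. We assume no genericity, no regularity of the invariant bundles and no non-integrability estimate at small scales.

Palis and Pugh asked in 1974 whether the time-one map of an Anosov flow can be approximated by Axiom~A diffeomorphisms~\cite[Problem~20]{PP}. This is the case for suspensions with constant roof. A stronger form of the question, going back to~\cite{BD}, asks whether the time-one map of a transitive Anosov flow which is not a suspension is robustly transitive. See \cite[Problem~1]{Wi}, \cite{BG} and the introduction of~\cite{TZ} for its history. The next theorem answers this question in the $C^r$-topology for every $r\geq2$.

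\begin{mainthm}[Obstruction to robust transitivity]
\label{thmB}
Let $\varphi_t$ be a transitive Anosov flow generated by a $C^r$ vector field, $2\leq r\leq\infty$. The following conditions are equivalent:
\begin{itemize}
\item the strong bundles are not jointly integrable,
\item $\varphi_1$ is $C^2$-robustly topologically mixing,
\item $\varphi_1$ is $C^r$-robustly transitive.
\end{itemize}
They hold whenever the flow has no global cross-section, and they imply that $\varphi_1$ is not a $C^2$-limit of Axiom~A diffeomorphisms.
\end{mainthm}

The closest earlier result is due to Tsujii and Zhang~\cite{TZ}, who gave the first robustly transitive time-one maps. They treat \emph{generic volume-preserving} Anosov flows on \emph{three-dimensional} manifolds, in the $C^s$-topology for \emph{large}~$s$. Theorem~\ref{thmB} removes these restrictions. On the other hand, for their flows they also prove exponential convergence to a unique physical measure, and our method gives no statement of that kind.

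Recall that $g$ is \emph{accessible} if any two points are joined by a path made of finitely many stable and unstable legs. Yang~\cite{Ya} proved that a volume-preserving accessible $C^2$-diffeomorphism with one-dimensional center is $C^1$-robustly transitive if its center exponent is not zero. Crovisier and Potrie~\cite{CP} obtained both minimal strong foliations on a $C^1$-open and dense set of partially hyperbolic diffeomorphisms with one-dimensional center and no trapping region. These results do not apply to a given map with neutral center.

\begin{mainthm}[Accessible systems]
\label{thmC}
Let $g$ be an accessible partially hyperbolic $C^2$-diffeomorphism with neutral center and without wandering points. Then $g$ is $C^2$-robustly topologically mixing. This applies in particular to
\begin{itemize}
\item accessible volume-preserving diffeomorphisms with neutral center,
\item accessible isometric circle extensions of transitive Anosov diffeomorphisms,
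\item partially hyperbolic automorphisms of three-dimensional Heisenberg nilmanifolds.
\end{itemize}
\end{mainthm}

Shi~\cite{Shi} showed that the automorphisms in the last item are $C^1$-limits of structurally stable diffeomorphisms with one attractor and one repeller. So they are $C^2$-robustly transitive and not $C^1$-robustly transitive, and the bound $B$ in Theorem~\ref{thmA} cannot be omitted. We do not know whether Theorem~\ref{thmA} holds in the $C^{1+\alpha}$-topology for all $\alpha>0$, nor whether both strong foliations are always minimal.

Let us describe the proof. If the center derivative of $f$ grows very slowly up to time $T$, we show that an unstable leaf can be brought within $T^{-1-\gamma}$ of any point in $2T$ steps, for some $\gamma>0$. If slow growth lasts forever, this leads to minimality. Otherwise it ends at a first time $N$. By bounded distortion, there is then a center interval of length roughly $1/N$ which is strongly expanded. Since $\gamma>0$, this interval can be reached from everywhere in a time much shorter than $N$, and hence with a loss much smaller than the expansion. This yields an expanding return, as in~\cite{BR}.

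Several ingredients have precedents. Finding center expansion inside every unstable leaf is the idea of Pujals and Sambarino~\cite{PS}. Effective estimates were derived from accessibility by Dolgopyat~\cite{Do} for isometric extensions. Lemma~\ref{l:invariance} is a finite-time relative of the invariance principle of Ledrappier~\cite{Le} and Avila and Viana~\cite{AV}, obtained by a F{\o}lner-type pigeonhole argument. The lemmas of Section~\ref{s:distortion} are quantitative forms of standard facts, compare~\cite{PSW,KT}.

The paper is arranged in the following way. Section~\ref{s:distortion} collects the distortion estimates, and Section~\ref{s:cycles} builds cycles of strong leaves whose holonomies are almost translations. In Section~\ref{s:effective} they are used to prove the effective transitivity estimate. The expanding return is constructed in Section~\ref{s:return}, which ends the proof of Theorem~\ref{thmA}. Theorems~\ref{thmB} and~\ref{thmC} are deduced in the last section.

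\medbreak
\noindent\textbf{Notation:} For a diffeomorphism $f$ with one-dimensional center we write
$$
a_n(x)=\|Df^n|_{E^c(x)}\|,\qquad \psi=\log a_1,\qquad D(n)=\max\{a_j(x):\,x\in M,\ |j|\leq n\}.
$$
Thus $D(n)^{-1}\leq a_j\leq D(n)$ for $|j|\leq n$. We denote by $W^*_\sigma(x)$ the ball of radius $\sigma$ in the leaf $W^*(x)$. A \emph{center arc} $I$ is a curve in a center leaf parametrized by arc length, and $|I|$ is its length. It may wind several times around a closed leaf. The letters $C$ and $c$ stand for positive constants that depend only on $g$ and $B$, and may change from line to line.

\section{Distortion along the center}
\label{s:distortion}

Fix $g$ and $B$ as in Theorem~\ref{thmA}. A diffeomorphism with neutral center is dynamically coherent and plaque expansive~\cite[Section~7]{HHU}. By~\cite[Theorem~7.1]{HPS}, every $f$ in a $C^1$-neighborhood $\cU_0$ of $g$ therefore has invariant foliations $W^{cs}$, $W^{cu}$ and $W^c$ tangent to $E^s\oplus E^c$, $E^c\oplus E^u$ and $E^c$. The foliations $W^c$ and $W^s$ subfoliate $W^{cs}$, the foliations $W^c$ and $W^u$ subfoliate $W^{cu}$, and local leaves vary continuously with $f$ and with the point.

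We will shrink $\cU_0$ finitely many times in this section and the next one. From now on $f\in\cU_0$ and $\|f\|_{C^2}\leq B$. Every statement about $f$ has a counterpart for $f^{-1}$, with $s$ and $u$ exchanged, which we use freely.

Choose a smooth metric and constants $\lambda<1$ and $K\geq\lambda^{-1}$ such that
$$
\|Df|_{E^s}\|\leq\lambda,\qquad \|Df^{-1}|_{E^u}\|\leq\lambda,\qquad \|Df^{\pm1}\|\leq K .
$$
Note that $\|Df^n|_{E^s\oplus E^c}\|\leq CD(n)$ for $n\geq0$. Since $D$ is submultiplicative and $g$ has neutral center, for any given $\varepsilon>0$ we may assume that
\begin{equation}
\label{eq:subexp}
D(n)\leq 2C_0e^{\varepsilon n}\quad\text{for all $n\geq0$.}
\end{equation}

We have \emph{local product structure} with a uniform constant $C_1$. That is, if $x$ and $y$ are close, then $W^u_\loc(x)\cap W^{cs}_\loc(y)$ is a single point, at leafwise distance at most $C_1d(x,y)$ from $x$ and from $y$. The same holds for $W^s$ and $W^{cu}$, for $W^s$ and $W^c$ in a local center-stable leaf, and for $W^u$ and $W^c$ in a local center-unstable leaf.

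\begin{defi}[Slides]
Let $*\in\{s,u\}$. A \emph{$*$-slide of size at most $\sigma$} is a homeomorphism $h\colon I\to I'$ between (the parameter intervals of) two center arcs, such that $h(x)\in W^*_\sigma(x)$ for all $x\in I$. The identity is a slide.
\end{defi}

Enlarging $C_1$, we fix a small $\delta_1>0$ with $2C_1\delta_1\leq1$ and the following property. If $|I|\leq\delta_1$, $x\in I$ and $y\in W^*_\sigma(x)$ with $\sigma\leq\delta_1$, then the local holonomy is a $*$-slide of $I$ which takes $x$ to $y$ and has size at most $C_1(|I|+\sigma)$. We also fix $k_0\geq1$ with $2C_1\lambda^{k_0}\leq1$.

\begin{lemma}
\label{l:psi}
The function $\psi$ is $\theta$-H\"older for some $\theta\in(0,1]$, and it is Lipschitz along center leaves. The exponent and the constants are uniform in $f$.
\end{lemma}
\begin{proof}
Let $\alpha(x,y)$ be the distance between the planes $E^s\oplus E^c$ at $x$ and at $y$ in the Grassmann bundle. By domination, for a large $k$ depending only on $g$, the map $Df^{-k}$ strongly contracts the fibers of this bundle in a fixed neighborhood of $E^s\oplus E^c$. Its Lipschitz constant is bounded in terms of $B$. Comparing the plane at $f^kx$ with the parallel transport of the plane at $f^ky$, we get
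$$
\alpha(x,y)\leq\tfrac12\,\alpha(f^kx,f^ky)+C\,d(f^kx,f^ky).
$$
This is trivial when the points are not close. Iterate this inequality, and do the same for $E^c\oplus E^u$ in the past. With $\kappa=2^{-1/k}$ we obtain
$$
|\psi(x)-\psi(y)|\leq C\sum_{n\in\mathbb{Z}}\kappa^{|n|}\,d(f^nx,f^ny).
$$
The bound $d(f^nx,f^ny)\leq\min\{C,K^{|n|}d(x,y)\}$ gives the first assertion. The second follows from~\eqref{eq:subexp} if $\kappa e^\varepsilon<1$.
\end{proof}

We fix $\varepsilon$ such that $\kappa e^{\varepsilon}<1$ and $\lambda e^{2\varepsilon}<1$.

\begin{lemma}
\label{l:slide}
A slide $h$ of size at most $\sigma\leq1$ is $C^1$, and $|\log |h'||\leq C\sigma^\theta$.
\end{lemma}
\begin{proof}
Suppose that $h$ is an $s$-slide, and let $J$ be a subarc of its domain. For large $n$, cut $J$ into arcs $J_i$ with $\lambda^{n/2}\leq|f^nJ_i|\leq2\lambda^{n/2}$. This is possible by~\eqref{eq:subexp}. The arcs $f^nJ_i$ and $f^nhJ_i$ are pointwise $\lambda^n$-close and tangent to a continuous line field. So the ratio of their lengths tends to $1$, uniformly in $i$. By Lemma~\ref{l:psi}, the oscillation of $\log a_n$ on $J_i$ and on $hJ_i$ is at most $Cne^{\varepsilon n}\lambda^{n/2}$, which tends to $0$. Hence
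$$
|hJ|=\lim_{n\to\infty}\int_J\frac{a_n(x)}{a_n(hx)}\,dx
=\int_J\exp\sum_{i\geq0}\big(\psi(f^ix)-\psi(f^ihx)\big)\,dx .
$$
The series converges uniformly and is bounded by $C\sigma^\theta$.
\end{proof}

We orient the arcs so that $h'>0$. The next lemma says that long arcs can be slid after a controlled number of iterates.

\begin{lemma}
\label{l:long}
Let $I$ be a center arc, $x\in I$, $y\in W^s_{\delta_1}(x)$ and $\sigma\in(0,1)$. If
$$
m\geq C\big(|I|\,D(m)+1+\log(1/\sigma)\big),
$$
then $f^mI$ has an $s$-slide of size at most $\sigma$ which takes $f^mx$ to $f^my$.
\end{lemma}
\begin{proof}
We treat each side of $x$ separately. Cut it at points $x=x_0,x_1,\dots,x_l$ into arcs of length at most $\delta_1/D(m)$, with $l\leq|I|D(m)/\delta_1+1$. Put $y_0=y$, and suppose that $y_i\in W^s_{\delta_1}(f^{ik_0}x_i)$ is given. The arc $f^{ik_0}[x_i,x_{i+1}]$ has length at most $\delta_1$, so it has an $s$-slide of size at most $2C_1\delta_1$ starting at $y_i$. After $k_0$ iterates this slide has size at most $\delta_1$, and we call $y_{i+1}$ the other endpoint of its image. At time $m\geq lk_0$ all these slides fit together and have size at most $\lambda^{m-lk_0}$.
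\end{proof}

The \emph{cost} of a finite sequence $x_0,\dots,x_n$ is $\sum_{i<n}d(fx_i,x_{i+1})$, and $n$ is its \emph{length}.

\begin{lemma}
\label{l:shadow}
If the cost $E$ of $x_0,\dots,x_n$ is at most $c$, then there is $y\in W^u_{CE}(x_0)$ such that $d(f^iy,x_i)\leq CD(n)E$ for $0\leq i\leq n$.
\end{lemma}
\begin{proof}
Choose times $0=i_0<\dots<i_l=n$ with $i_1\leq k_0$ and $i_{j+1}-i_j=k_0$ for $j\geq1$. Put $F_j=f^{i_{j+1}-i_j}$ and $e_j=d(F_j^{-1}x_{i_{j+1}},x_{i_j})$, so that $\sum e_j\leq CE$. Starting from $z_l=x_n$, define
$$
z_j=W^u_\loc(x_{i_j})\cap W^{cs}_\loc(F_j^{-1}z_{j+1}).
$$
Let $u_j$ and $v_j$ be the leafwise distances from $z_j$ to $x_{i_j}$ and to $F_j^{-1}z_{j+1}$. Both are at most $C_1e_j+u_{j+1}/2$ for $j\geq1$, and at most $C_1(e_0+u_1)$ for $j=0$. So the points are well defined and $\sum(u_j+v_j)\leq CE$. Take $y=z_0$. Paths in center-stable leaves are stretched by at most $CD(n)$ in $n$ forward iterates. Therefore $d(f^{i_j}y,z_j)\leq CD(n)\sum v_i$, and the estimate follows for all $i$.
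\end{proof}

\section{Cycles of strong leaves}
\label{s:cycles}

\subsection{Connecting two points.}
Transitivity of $g$ is used only through the following lemma.

\begin{lemma}
\label{l:coarse}
Given $\sigma>0$, there is $n_0$ such that the following holds for $f$ close enough to $g$. For all $p,q\in M$ there are $y\in W^u_\sigma(p)$ and $0\leq j\leq n_0$ with $f^jy\in W^{cs}_\sigma(q)$.
\end{lemma}
\begin{proof}
Let $\sigma'>0$ be small. There are $x$ and $j\geq0$ with $d(x,p)<\sigma'$ and $d(g^jx,q)<\sigma'$. Since $Dg^j$ is bounded on $E^s\oplus E^c$ independently of $j$, the point $y_0=W^u_\loc(p)\cap W^{cs}_\loc(x)$, taken for $g$, satisfies $d(g^jy_0,q)<C\sigma'$. The existence of such a point in the $C\sigma'$-disc of $W^u(p)$ is an open condition on $(f,p,q)$. By compactness, $j$ can be bounded uniformly. Finally take $y=f^{-j}\big(W^u_\loc(f^jy_0)\cap W^{cs}_\loc(q)\big)$.
\end{proof}

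\begin{defi}[Cycles]
\label{d:cycle}
Let $x\in W^u_\loc(y)$ and $x'\in W^s_\loc(x)$ be close to $y$, and put
$$
y'=W^u_\loc(x')\cap W^{cs}_\loc(y),\qquad y''=W^s_\loc(y')\cap W^c_\loc(y).
$$
The path with vertices $y,x,x',y',y''$ is the \emph{cycle} determined by $(y,x,x')$. Its \emph{gap} is the center distance from $y$ to $y''$. The strong bundles are \emph{jointly integrable} if all sufficiently small cycles have gap zero.
\end{defi}

The last two legs and the gap are bounded by a constant times the sum of the first two legs. By hypothesis, $g$ has arbitrarily small cycles with positive gap. So there is $c_0>0$ such that every $f\in\cU_0$ has a cycle $(y,x,x')$ with gap at least $c_0$ and with legs much shorter than $\delta_1$. We call it the \emph{basic cycle}.

A \emph{move} takes a point $x$ to $f^{\pm1}x$, or to a point of $W^s_{\delta_1}(x)$ or $W^u_{\delta_1}(x)$.

\begin{lemma}
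\label{l:moves}
There is $\nu$ such that any point can be taken to any other by at most $\nu$ moves.
\end{lemma}
\begin{proof}
In the basic cycle, let $x'$ tend to $x$ inside its stable leaf. Then $y''$ sweeps a center arc of length $c_0$, whose points are all four moves away from $y$. By local product structure, every point in a ball of some radius $c_1>0$ around the midpoint of this arc is two moves away from the arc. By Lemma~\ref{l:coarse} with $\sigma<\min\{c_1,\delta_1/C_1\}$, every point is at most $n_0+1$ moves away from this ball.
\end{proof}

We keep these values of $\sigma$ and $n_0$ in the sequel. The neighborhood $\cU_0$ is now fixed.

\subsection{Cycles that act as translations.}
Sliding a short center arc along the four legs of a cycle gives a map of a center leaf to itself.

\begin{lemma}
\label{l:cycles}
There is $\beta\in(0,1]$ with the following property. For every $r\in(0,c)$ there are a point $z$ and an arc length coordinate $s$ on $W^c_\loc(z)$, vanishing at $z$, such that for each $t\in[0,4r]$ some composition $h_t\colon[-r,r]\to W^c_\loc(z)$ of four slides of size at most $1$ satisfies
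$$
|h_t(s)-s-t|\leq Cr^{1+\beta}\quad\text{for all $s\in[-r,r]$.}
$$
\end{lemma}
\begin{proof}
Take the basic cycle and a large $n$. Cut its stable leg from $x$ to $x'$ into $k=\lceil K^{2n}\rceil$ pieces of length at most $K^{-2n}$, with endpoints $x_0,\dots,x_k$. Put $y_i=W^u_\loc(x_i)\cap W^{cs}_\loc(y)$, and let $\pi$ be the projection of $W^{cs}_\loc(y)$ onto $W^c_\loc(y)$ along stable leaves. Since $\pi y_0=y$ and $\pi y_k=y''$, the center distance from $\pi y_i$ to $\pi y_{i+1}$ is at least $c_0/k$ for some $i$. The cycle $(y_i,x_i,x_{i+1})$ has $y_{i+1}$ as its fourth vertex. By Lemma~\ref{l:slide}, its gap is at least $cK^{-2n}$.

Apply $f^{-j}$ to this cycle for $j\leq n$. The first leg gets shorter, and the second has length at most $K^{j-2n}$. By induction on $j$, the image is the cycle determined by the images of the first three vertices. For $j=n$ we obtain a cycle at $z=f^{-n}y_i$ whose legs are at most $C\lambda^n$ and whose gap is at least $cK^{-3n}$.

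Let $n$ be the largest integer with $cK^{-3n}\geq4r$. Then $\lambda^n\leq Cr^{\beta'}$, where $\beta'=\log(1/\lambda)/(3\log K)\leq1/3$. Orient $W^c_\loc(z)$ from $z$ towards the last vertex. By shortening the second leg we find, for each $t\in[0,4r]$, a cycle from $z$ to the point $t$ with legs at most $Cr^{\beta'}$. The corresponding four slides of $[-r,r]$ have size at most $Cr^{\beta'}$ and preserve the local orientation of $E^c$. Their composition satisfies $h_t(0)=t$ and, by Lemma~\ref{l:slide}, $|h_t'-1|\leq Cr^{\theta\beta'}$. Take $\beta=\theta\beta'$.
\end{proof}

\section{Effective transitivity}
\label{s:effective}

Put $b=\beta/100$. The aim of this section is the following estimate.

\begin{prop}
\label{p:steer}
There is $T_0$ such that the following holds if $T\geq T_0$ is an integer with $3D(T)\leq T^b$. For all $p,q\in M$ there are $0\leq n\leq2T$ and $y\in W^u_\varrho(p)$ such that
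$$
f^ny\in W^{cs}_\varrho(q),\qquad\text{where }\varrho=T^{-1-50b}.
$$
\end{prop}

The inequalities below are valid for $T_0$ large. We write
$$
Q=T^b,\qquad \delta=T^{-2-2/\theta},\qquad m=\lceil Q^7\rceil,\qquad \eta=Q^8/T,\qquad r=Q^{14}/T .
$$
Note that $T\delta^\theta\leq1/T$ and $\lambda^{m-1}<\delta$.

\subsection{Weights.}
A \emph{chain} is a sequence $x_0,\dots,x_n$ with $d(fx_i,x_{i+1})<\delta$ for all $i<n$. Its \emph{weight} is $\prod_{i<n}e^{-\psi(x_i)}$. If $n\leq T$, Lemmas~\ref{l:shadow} and~\ref{l:psi} give a point $y$ with
$$
\Big|\sum_{i<n}\psi(x_i)-\log a_n(y)\Big|\leq CT(QT\delta)^\theta\leq\log3 .
$$
So chains of length at most $T$ have weight in $[Q^{-1},Q]$.

Let $w_n(x)$ be the supremum of the weights of the chains of length at most $n$ which start in the open ball $B(p,\delta)$ and end at $x$. If there is no such chain, put $w_n(x)=0$. These functions are lower semicontinuous, $w_n\leq w_{n+1}$, and $w_n\leq Q$ for $n\leq T$.

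Define $Lw(x)=w(f^{-1}x)\,a_{-1}(x)$. This operator pushes forward densities on center arcs, that is, $\int_{fI}Lw=\int_Iw$. By adding one point to a chain we see that
\begin{equation}
\label{eq:jump}
w_{n+1}(x')\geq Lw_n(x)\quad\text{whenever $d(x,x')<\delta$.}
\end{equation}
In particular $w_{n+j}\geq L^jw_n$. Together with Lemma~\ref{l:slide}, for a slide $h$ of size less than $\delta$ we get
\begin{equation}
\label{eq:smallslide}
(w_{n+1}\circ h)\,h'\geq e^{-C\delta^\theta}Lw_n .
\end{equation}

Now let $h$ be a slide of size at most $1$. We claim that
\begin{align}
L^{-m}w_{n+m}&\geq e^{-C\delta^\theta}(w_n\circ h)\,h' &&\text{if $h$ is an $s$-slide,}\label{eq:s}\\
(w_{n+m}\circ h)\,h'&\geq e^{-C\delta^\theta}L^mw_n &&\text{if $h$ is a $u$-slide.}\label{eq:u}
\end{align}
In the first case $\tilde h=f^mhf^{-m}$ has size less than $\delta$. By~\eqref{eq:jump} and Lemma~\ref{l:slide}, $w_{n+m}\geq e^{-C\delta^\theta}(L^mw_n\circ\tilde h)\,\tilde h'$, and we pull this back by $f^m$. In the second case we apply~\eqref{eq:smallslide} to $f^{1-m}hf^{m-1}$ and push forward by $f^{m-1}$.

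\subsection{Windows.}
We will measure the mass of $w_n$ on a family of arcs that travel with the chains. A \emph{step} replaces a center arc $I$ by the image of $fI$ under a slide of size at most $\delta/2$. Along a sequence of steps, every point of $I$ follows a chain. Hence a sequence of $j\leq T$ steps, leading from $I$ to $I'$, has derivative between $(2Q)^{-1}$ and $2Q$. By~\eqref{eq:smallslide} it also satisfies
\begin{equation}
\label{eq:mass}
\int_{I'}w_{n+j}\geq e^{-C/T}\int_Iw_n .
\end{equation}

Start with the center arc of length $Q^4$ and midpoint $p$. Let $\cI_n$ be the family of arcs obtained from it by at most $n$ steps. We call them \emph{windows}. For $n\leq T$ their lengths lie between $Q^3/2$ and $2Q^5$.

\begin{lemma}
\label{l:route}
Let $I\in\cI_n$ with $n+3m\leq T$, and let $x\in M$. Then $I$ can be taken in at most $3m$ steps to a window which contains the center arc of length $2Q$ with midpoint $x$.
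\end{lemma}
\begin{proof}
Let $o$ be the midpoint of $I$. By Lemma~\ref{l:coarse} there are $y\in W^u_{\delta_1}(f^{m+1}o)$, $j\leq n_0$ and $x'\in W^c_{\delta_1}(f^{-m}x)$ such that $f^jy\in W^s_{\delta_1}(x')$. Windows have length at most $2Q^5$ and $D(m)\leq Q$. So Lemma~\ref{l:long} applies to them with $\sigma=\delta/2$, both for $f$ and for $f^{-1}$.

Applied to $f^{-1}$ and to the window $f^{m+1}I$, it gives a $u$-slide of $fI$ which takes $fo$ to $f^{-m}y$. This is the first step. After $m+j$ further iterates we have a window $J$ in which $o$ has become $f^jy$. By the same lemma, $f^mJ$ has an $s$-slide which takes $f^{m+j}y$ to $f^mx'$. We have used $2m+j+1\leq3m$ steps. The last window extends at least $(Q^3/4)/(2Q)\geq 2Q$ on both sides of $f^mx'$, and the center distance from $f^mx'$ to $x$ is at most $Q$.
\end{proof}

\subsection{An almost invariant density.}
The sequence
$$
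V_n=\sup_{I\in\cI_n}\int_Iw_n
$$
is non-decreasing, with $V_0\geq\delta$ and $V_T\leq2Q^6$. The interval $[0,T]$ contains $\lfloor T/4m\rfloor$ consecutive blocks of length $4m$. On one of them, $\log V_n$ increases by at most $Cm(\log T)/T$. So we can fix $n\in[3m,T-m]$ such that
$$
V_{n+m}\leq(1+\eta)V,\qquad\text{where }V=V_{n-3m}.
$$
Put $w=w_n$, and let $\mu$ be the measure with density $w$ along center arcs.

\begin{lemma}
\label{l:invariance}
Let $h\colon J\to J'$ be a slide of size at most $1$, or the restriction of $f^{\pm1}$, where $J$ and $J'$ are center arcs of length at most $1$. Then
$$
|\mu(hA)-\mu(A)|\leq C\eta V\quad\text{for every Borel set $A\subset J$.}
$$
\end{lemma}
\begin{proof}
Take a window of $\cI_{n-3m}$ on which $w_{n-3m}$ has mass at least $(1-1/T)V$. By Lemma~\ref{l:route} and~\eqref{eq:mass}, every center arc $J_0$ of length at most $Q$ lies in a window $I\in\cI_n$ with $\mu(I)\geq(1-\eta)V$. For $0\leq j\leq m$ we have $f^jI\in\cI_{n+m}$ and $L^{-j}w_{n+m}\geq w$. Therefore
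$$
0\leq\int_{J_0}(L^{-j}w_{n+m}-w)\leq\int_{f^jI}w_{n+m}-\mu(I)\leq2\eta V .
$$
Write $\|F\|$ for the supremum of $\int|F|$ over the center arcs of length at most $1$. We apply the inequality to such arcs and to their preimages under $f^j$, whose lengths are at most $Q$. This gives
$$
\|w_{n+m}-w\|\leq2\eta V,\qquad \|L^{-m}w_{n+m}-w\|\leq2\eta V,\qquad \|L^jw-w\|\leq4\eta V
$$
for $0\leq j\leq m$. Also $\|w\|\leq2V$ and $\delta^\theta\leq\eta$.

The third estimate with $j=1$ settles the case of $f^{\pm1}$. For an $s$-slide, \eqref{eq:s} and the second estimate give $\mu(hA)\leq\mu(A)+C\eta V$. For a $u$-slide, \eqref{eq:u} and the first and third estimates give $\mu(hA)\geq\mu(A)-C\eta V$. The opposite inequalities follow by considering $h^{-1}$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:steer}.}
Take $z$, the coordinate $s$ and the maps $h_t$ given by Lemma~\ref{l:cycles} for our value of $r$. Let $\rho=Cr^{1+\beta}$ be the error in that lemma, with $C\geq1$. Then $T^{-2}\leq\rho\leq r$.

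Some window has $\mu$-mass at least $V/2$ and length at most $2Q^5$. So, for a small constant $c$, some center arc of length $cr$ has mass at least $crV/(8Q^5)$. Note that $r/Q^5=Q\eta$. Take the midpoint of this arc to $z$ by at most $\nu$ moves, and carry the arc along by the corresponding slides and iterates. These have bounded derivatives, so the arc lands inside $[-r,r]$ if $c$ is small. By Lemma~\ref{l:invariance} it loses mass at most $C\eta V$. Hence
\begin{equation}
\label{eq:lower}
\mu([-r,r])\geq cQ\eta V .
\end{equation}

Let $S=\{s\in[-6r,6r]:w(s)>0\}$, and let $\hat S$ be the closed $\rho$-neighborhood of $S$ defined by $\hat S=S+[-\rho,\rho]$. For $t\in[0,4r]$ put
$$
A_t=\{s\in[-r,r]:\,s+t\notin\hat S\}.
$$
The function $w$ vanishes on $h_t(A_t)$, so $\mu(A_t)\leq C\eta V$ by Lemma~\ref{l:invariance}. For each $s\in[-r,r]$, the interval $[s,s+4r]$ contains $[r,3r]$. Thus, by Fubini's theorem,
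$$
\mu([-r,r])\cdot\Leb\big([r,3r]\setminus\hat S\big)\leq\int_0^{4r}\mu(A_t)\,dt\leq Cr\eta V .
$$
With~\eqref{eq:lower} we find $\Leb([r,3r]\setminus\hat S)\leq Cr/Q<r$.

Repeat the whole construction with $f^{-1}$ and $q$ in place of $f$ and $p$, keeping $z$ and the maps $h_t$. We get a set $S'$ with the same property. Then $\hat S$ and $\hat S'$ intersect, so there are $x\in S$ and $x'\in S'$ with $d(x,x')\leq2\rho$.

The point $x$ is the end of a chain of length $j\leq T$ starting in $B(p,\delta)$. Replace the first point of this chain by $p$ and apply Lemma~\ref{l:shadow}. Since $CQT\delta\leq\rho$, there is $y_0\in W^u_\rho(p)$ with $d(f^jy_0,x)\leq\rho$. In the same way there are $k\leq T$ and $y_0'\in W^s_\rho(q)$ with $d(f^{-k}y_0',x')\leq\rho$. Put
$$
y=f^{-j}\big(W^u_\loc(f^jy_0)\cap W^{cs}_\loc(f^{-k}y_0')\big).
$$
Then $y\in W^u_{C\rho}(p)$ and $f^{j+k}y\in W^{cs}_{CQ\rho}(q)$. Finally,
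$$
CQ\rho\leq CQ^{29}T^{-1-\beta}=CT^{-1-71b}\leq\varrho .
$$
This proves Proposition~\ref{p:steer}. \qed

\section{The expanding return and proof of Theorem~\ref{thmA}}
\label{s:return}

Let $N_0$ be a large integer, depending only on $g$ and $B$. We choose $\cU\subset\cU_0$ so that $D(N_0)\leq2C_0$ for all $f\in\cU$. There are two cases, according to whether
\begin{equation}
\label{eq:slow}
D(n)\leq2C_0\,n^{b/2}
\end{equation}
holds for all $n\geq1$ or not. Observe that for large $T$, inequality~\eqref{eq:slow} at $n=T$ implies the hypothesis of Proposition~\ref{p:steer}.

\subsection{The case of slow growth.}

\begin{prop}
\label{p:slow}
If~\eqref{eq:slow} holds for all $n\geq1$, then both strong foliations are minimal.
\end{prop}
\begin{proof}
Take any large $T$ and put $\varrho'=(K+1)\varrho$. Apply Proposition~\ref{p:steer} to $fp$ and $f^{-1}q$. It shows that any two points $p,q$ are joined by a sequence of length between $2$ and $2T+2$ and cost at most $\varrho'$. We first make the length independent of the points.

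Fix $o\in M$. Let $\cL$ be the set of lengths $l\in[1,4T+5]$ of sequences from $o$ to $o$ with cost at most $3\varrho'$, and let $d=\gcd\cL$. Consider the sequences from $o$ to $q$ with length at most $2T+3$ and cost at most $2\varrho'$. Appending a fixed sequence from $q$ back to $o$, we see that they all have the same length $l(q)$ modulo $d$. Moving the last point of a sequence shows that $l(q)$ is locally constant, and therefore constant. Appending $fq$ shows that $l(fq)=l(q)+1$. So $d=1$.

Let $a=\max\cL$ and $n_*=a^2+4T+4$. Every residue modulo $a$ is a sum of fewer than $a$ elements of $\cL$. Given $p$ and $q$, join $p$ to $o$ and $o$ to $q$. Insert at $o$ fewer than $a$ loops to make the total length congruent to $n_*$ modulo $a$. Then insert at most $n_*/a\leq CT$ loops of length $a$. We obtain a sequence from $p$ to $q$ of length exactly $n_*\leq CT^2$ and cost at most $CT\varrho$.

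Given $x\in M$, take $p=f^{-n_*}x$. By Lemma~\ref{l:shadow}, the distance from $W^u(x)$ to $q$ is at most
$$
CD(n_*)\,T\varrho\leq CT^{-49b}.
$$
As $T$ is arbitrary, $W^u(x)$ is dense. The same argument applies to $f^{-1}$.
\end{proof}

\subsection{Constructing the expanding return.}
Assume now that~\eqref{eq:slow} fails for the first time at $N$. Then $N>N_0$, and $G=D(N)$ satisfies $N^{b/2}\leq G\leq CN^{b/2}$. Since $D(N)>D(N-1)$, the value $G$ is attained by $a_N$ or by $a_{-N}$. Replacing $f$ by $f^{-1}$ if necessary, we suppose that $a_N(z_0)=G$ for some point $z_0$. We will prove that $W^s$ is minimal.

Put $T=\lceil N^{1-b}\rceil$, $\varrho=T^{-1-50b}$ and $\rho_0=1/(NG)$. For $N_0$ large we have $2T<N$, and Proposition~\ref{p:steer} applies. Moreover,
\begin{equation}
\label{eq:scales}
\frac{G}{D(2T)}\geq cN^{b^2/2},\qquad \frac{\rho_0}{D(2T)}\geq cN^{-1-b},\qquad \varrho\leq N^{-1-48b}.
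\end{equation}
The expansion at $z_0$ persists at the scale $\rho_0$:
\begin{equation}
\label{eq:expand}
a_N\geq cG\quad\text{on }W^{cs}_{2\rho_0}(z_0).
\end{equation}
Indeed, a point of this disc is joined to $z_0$ by a stable leg and a center leg of lengths at most $C\rho_0$. Along the first, $\log a_N$ varies by at most $C$, because $\psi$ is H\"older. Along the second it varies by at most $CNG\rho_0=C$, because $\psi$ is Lipschitz on center leaves.

The role of the intervals in Duminy's argument is played by the \emph{strips}
$$
\Sigma(x,\ell,\sigma)=\bigcup_{x'\in W^c_\ell(x)}W^u_\sigma(x').
$$

\begin{lemma}
\label{l:return}
For every $x\in M$ and $0<\ell\leq\rho_0$ there are $0\leq n\leq2T$ and $x_1\in W^{cs}_\varrho(z_0)$ such that
\begin{enumerate}
\item $f^n\Sigma(x,\ell,\delta_1)\supset\Sigma(x_1,\ell',\delta_1/2)$, where $\ell'=c\ell/D(2T)$,
\item $f^{n+N}\Sigma(x,\ell,\delta_1)\supset\Sigma(f^Nx_1,2\ell,\delta_1)$.
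\end{enumerate}
\end{lemma}
\begin{proof}
By Proposition~\ref{p:steer} there are $y\in W^u_\varrho(x)$ and $n\leq2T$ with $x_1=f^ny\in W^{cs}_\varrho(z_0)$. The $u$-slide of $W^c_\ell(x)$ which takes $x$ to $y$ has size at most $C(\ell+\varrho)\leq\delta_1/2$. By Lemma~\ref{l:slide}, its image contains $W^c_{c\ell}(y)$, and we may take $c\leq1$. So $\Sigma(x,\ell,\delta_1)\supset\Sigma(y,c\ell,\delta_1/2)$, and the first item follows.

The arc $W^c_{\ell'}(x_1)$ lies in $W^{cs}_{2\rho_0}(z_0)$. By~\eqref{eq:expand} and~\eqref{eq:scales}, its image under $f^N$ extends at least
$$
cG\ell'\geq cN^{b^2/2}\ell\geq2\ell
$$
on both sides of $f^Nx_1$. Since $\lambda^{-N}\geq2$, the second item follows.
\end{proof}

Let $H=B(z_0,2\varrho)$. For a non-empty open set $U$, define
$$
\cN(U)=\{n\in\mathbb{Z}:\ f^nU\text{ meets every stable leaf that meets }H\}.
$$

\begin{lemma}
\label{l:hub}
The set $\cN(U)$ contains a positive integer. Moreover, for every stable leaf $W$ there is $0\leq k\leq2T$ such that $f^{-k}W$ meets $H$.
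\end{lemma}
\begin{proof}
Some positive iterate of $U$ contains a strip $\Sigma(x,\ell,\delta_1)$ with $\ell>0$. Applying the second item of Lemma~\ref{l:return} repeatedly, we find an iterate which contains such a strip with $\ell=\rho_0$. By the first item and~\eqref{eq:scales}, a further iterate contains a center-unstable disc of radius $cN^{-1-b}$ around a point $x_1\in W^{cs}_\varrho(z_0)$. The local stable leaf of any point of $H$ meets $W^{cu}_{3C_1\varrho}(x_1)$. This set lies in the disc, because $\varrho\leq N^{-1-48b}$.

The second assertion is Proposition~\ref{p:steer} for $f^{-1}$, with $p\in W$ and $q=z_0$.
\end{proof}

\subsection{Minimality of the stable foliation.}
The set $\cN=\cN(H)$ is closed under addition and contains a positive integer. Let $d=\gcd\cN$. We show that $d=1$.

By Lemma~\ref{l:hub} and the continuity of $W^s$, each $x\in M$ has an open neighborhood $U_x$ and an integer $k_x$ such that $f^{-k_x}W$ meets $H$ for every stable leaf $W$ meeting $U_x$. If $U\subset U_x$ and $n\in\cN(U)$, then $n+k_x\in\cN$, and so $n\equiv-k_x$ modulo $d$. Taking $U=U_x\cap U_{x'}$, we see that $k_x\equiv k_{x'}$ whenever this set is non-empty. As $M$ is connected, all the $k_x$ are congruent. Now choose $U$ so small that each of $U$ and $f^{-1}U$ lies in some $U_x$. Since $\cN(f^{-1}U)=\cN(U)+1$, we conclude that $d=1$. Hence $\cN$ contains all large integers.

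Let $W$ be a stable leaf. Applying Lemma~\ref{l:hub} to a large forward iterate of $W$, we find $n\in\cN$ such that $f^nW$ meets $H$. Then $f^nW$ meets $f^nH$, that is, $W$ meets $H$. So every stable leaf meets $H$. Given an open set $U\neq\emptyset$, take $n\in\cN(U)$. The leaf $f^nW$ meets $H$, hence it meets $f^nU$, and so $W$ meets $U$. Therefore $W^s$ is minimal.

\subsection{End of the proof of Theorem~\ref{thmA}.}
In both cases one of the strong foliations is minimal, say $W^s$. Let $U$ and $U'$ be non-empty open sets. By minimality and compactness, all stable discs of a sufficiently large radius meet $U$. The set $f^{-n}U'$ contains such a disc for every large $n$. Thus $f$ is topologically mixing.

Finally, if $B>\|g\|_{C^2}$, the diffeomorphisms $f\in\cU$ with $\|f\|_{C^2}\leq B$ form a $C^2$-neighborhood of $g$. Theorem~\ref{thmA} is proved. \qed

\section{Anosov flows and accessible systems}

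\subsection{Proof of Theorem~\ref{thmB}.}
Let $X$ be the generator of the flow. The map $\varphi_1$ is partially hyperbolic, and it has neutral center because it preserves $X$. By a theorem of Plante~\cite{Pl}, either the strong foliations of a transitive Anosov flow are minimal, or the flow is a suspension with constant roof. In the latter case the strong bundles are jointly integrable. So the first condition implies that $\varphi_1$ is transitive, and the second condition follows from Theorem~\ref{thmA}. The second condition clearly implies the third.

Suppose now that the strong bundles are jointly integrable. The following argument is essentially Plante's. For each $x$, the set $P_x=\bigcup_{y\in W^s_\loc(x)}W^u_\loc(y)$ is locally saturated by both strong foliations. The formula $\vartheta_x(\varphi_tP_x)=t$ defines a continuous function near $x$. It is constant on local strong leaves and increases with unit speed along the flow. So the differences $\vartheta_x-\vartheta_{x'}$ are locally constant, and they define a class $\omega\in H^1(M,\mathbb{R})$.

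There are arbitrarily $C^r$-small smooth closed $1$-forms $\xi$ such that $\omega+[\xi]$ is rational. Adding local primitives of $\xi$ to the functions $\vartheta_x$, we obtain a continuous map $\Theta\colon M\to\mathbb{R}/k^{-1}\mathbb{Z}$ for some integer $k\geq1$. Its derivative along $X$ is $1+\xi(X)$. Therefore the flow $\tilde\varphi_t$ of $X/(1+\xi(X))$ satisfies
$$
\Theta\circ\tilde\varphi_t=\Theta+t .
$$
The map $\tilde\varphi_1$ is $C^r$-close to $\varphi_1$ and preserves the non-constant function $\Theta$. So it is not transitive, and the third condition fails. This proves the equivalence. It also shows that joint integrability produces the global cross-section $\Theta^{-1}(0)$.

It remains to exclude Axiom~A approximations. A transitive Axiom~A diffeomorphism is Anosov. For an Anosov diffeomorphism, the lengths of the iterates of any non-trivial $C^1$ arc are unbounded in the future or in the past. On the other hand, a diffeomorphism $f$ which is $C^1$-close to $\varphi_1$ moves each point along its own center leaf by a bounded positive distance (\cite{HPS}, see also~\cite[Theorem~A]{Ma}). If this leaf is not closed, all iterates of the center arc from $x$ to $fx$ have bounded length. So $f$ is not Anosov. \qed

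\subsection{Proof of Theorem~\ref{thmC}.}
By a theorem of Brin~\cite{Br}, an accessible partially hyperbolic diffeomorphism without wandering points is transitive. If the strong bundles were jointly integrable, the accessibility classes would be the leaves of a codimension-one topological foliation transverse to $E^c$. Each of them would meet a center arc in a countable set, which contradicts accessibility. So Theorem~\ref{thmA} applies.

Volume-preserving maps have no wandering points. In an isometric circle extension of a transitive Anosov diffeomorphism, the periodic fibers are dense and consist of recurrent points. Finally, a partially hyperbolic automorphism of a three-dimensional Heisenberg nilmanifold preserves volume and acts isometrically on $E^c$. It is accessible because its bundles are smooth and the Lie bracket of $E^s$ and $E^u$ spans $E^c$. \qed

\end{document}
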